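\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\PP{\mathbb P}
\def\bD{\mathbf D}
\def\DD{\mathcal D}
\def\EE{\mathcal E}
\def\XX{\mathcal X}
\def\BB{\mathcal B}
\def\Oh{\mathcal O}
\def\Hd{\mathcal H_{\mathbf d}}
\def\poly{\mathrm{poly}}
\def\smin{\sigma_{\min}}
\title{\bf Counting Real Zeros at a Cost\\ Polylogarithmic in the Condition Number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quote}
{\small {\bf Abstract.}
Let $f$ be a system of $n$ real forms in $n+1$ variables, with degrees at most $\bD$, at most $S$ terms in each form, and condition number $\kappa(f)$. We give a Las Vegas algorithm that counts and approximates the real zeros of $f$ in $S(2\bD-1)^n\poly(n,\bD,\log\kappa(f))$ expected bit operations. When a bound on $\kappa(f)$ is supplied, $(2\bD-1)^n$ can be replaced by the B\'ezout number. The count tolerates relative errors up to $1/(2\kappa(f))$ in the data. The main tool is a worst-case bound for homotopy continuation: the mean number of steps over the paths of a linear homotopy can be made logarithmic in the largest condition number along these paths.}
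\end{quote}

\section{Introduction}

The real zeros of $n$ polynomials of degree at most $\bD$ can be counted with $\bD^{\Oh(n)}$ exact operations by the critical point method~\cite{GV,BPR}. The fastest symbolic solvers, which deal with nonsingular solutions or generic systems, have a bit cost essentially quadratic in the B\'ezout number~\cite{SS18,HL}. This is the size of the exact description they produce. The bound given in~\cite{SS18} for then isolating the solutions is cubic.

Cucker, Krick, Malajovich and Wschebor~\cite{CKMW1} gave a counting algorithm for inexact data, based on refining a grid on the sphere. In terms of a condition number $\kappa(f)$, its cost is about $(Cn\bD^2\kappa(f)^2)^{2n}$, and it asks for a round-off unit of order $\kappa(f)^{-5}$. Later work studied the geometry and distribution of $\kappa(f)$~\cite{CKMW2,CKMW3}, and improved grid methods by adaptive subdivision~\cite{TC} and by a change of norm~\cite{CET}; see also~\cite[Chapter~19]{BC}. The worst-case bounds for these methods remain powers of the condition number with exponent proportional to $n$. Tonelli-Cueto and Tsigaridas~\cite{TT} used local approximations of low degree to bound the number of real zeros by $\bD^{n/2}\poly(n,\log\bD,\log\kappa(f))^n$, and proposed algorithms on this basis. There the dependence is on $\log\kappa(f)$, but its exponent still grows with $n$.

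Homotopy methods follow one path for each complex zero, and are efficient on random complex systems~\cite{BP,BC11,Lairez}. For a given system, the available bounds on the number of steps are polynomial in the condition numbers met along the path~\cite{Shub}. Moreover, $\kappa(f)$ says nothing about the non-real zeros of $f$, which may be singular or infinite in number.

Here we remove both obstacles to the use of homotopies. The resulting cost is a polynomial in $\log\kappa(f)$ of degree independent of $n$, and its exponential factor is close to the B\'ezout number.
\smallskip

Let $\Hd$ be the space of systems $f=(f_1,\dots,f_n)$ with $f_i\in\R[X_0,\dots,X_n]$ homogeneous of degree $d_i\ge1$. Put $\bD=\max\{2,d_1,\dots,d_n\}$ and $\DD=d_1\cdots d_n$, and let $S$ bound the number of terms of each $f_i$. We write $Z(f)$ for the zero set of $f$ in the unit sphere $S^n$, and $\#_\R(f)=|Z(f)|/2$. The definition of $\kappa(f)$ is recalled in Section~\ref{sec:prel}.

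Cost will always mean the number of bit operations. Algorithms may draw random bits, and they read the binary digits of the coefficients as needed. We assume that $f$ has been scaled by a power of two so that its Weyl norm lies in $[1/4,1]$. Logarithms are in base two, and $\poly$ denotes a polynomial with universal degree and coefficients.

\begin{theorem}\label{th:main}
There are a universal constant $C$ and a randomized algorithm with the following properties, for every $f\in\Hd$ with $\kappa(f)<\infty$.
\begin{description}
\item[(1)] It halts with probability one, and its output is always $\#_\R(f)$.
\item[(2)] Its expected cost is at most
$$
\min\left\{S(2\bD-1)^n,\ \Bigl(C\bD\Bigl(1+\frac{\log\kappa(f)}{n}\Bigr)\Bigr)^n\right\}\poly(n,\bD,\log\kappa(f)).
$$
\item[(3)] A variant, which is also given a number $\bar\kappa\ge\kappa(f)$, returns $\#_\R(f)$ at expected cost
$$
\DD\,S\,\poly(n,\bD,\log\bar\kappa).
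$$
\item[(4)] Parts (1) and (2) remain true if the coefficients of $f$ are supplied with relative errors at most
$$
u\le\frac1{2\kappa(f)}.
$$
So does Part (3), if the variant is run with $3\bar\kappa$.
\item[(5)] Within the bounds of (2) and (3), it also finds, for each $\zeta\in Z(f)$, a vector $x$ such that Newton's iteration on $S^n$ from $x/\|x\|_2$ converges quadratically to $\zeta$.
\end{description}
\end{theorem}

\begin{remark}
{\bf (i)} For quadratic systems the bounds are $3^n\poly(n,\log\kappa(f))$ and $2^n\poly(n,\log\bar\kappa)$. For an algorithm that lists the zeros, the second is optimal up to the polynomial factor: the system $(X_i^2-X_0^2)_{i\le n}$ has $2^n$ zero rays and condition number $\Oh(n)$.

\noindent{\bf (ii)} The expectations refer only to the random bits of the algorithm. No genericity is asked of $f$. We do give up two features of~\cite{CKMW1}, namely determinism and polynomial parallel time. We have not optimized the polynomial factors, and we claim no gain over specialized methods for small $n$.

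\noindent{\bf (iii)} Theorems~\ref{th:track} and~\ref{th:solve} concern complex systems and may be of independent use. The second implies that one zero of any system with the full number of simple zeros can be found in expected time polynomial in the input size and in the \emph{logarithm} of a bound on its condition.

\noindent{\bf (iv)} Several ideas come from earlier work. In one variable, steps of high order were analyzed through critical values by Shub and Smale~\cite{SS85}. Kim, Martens and Sutherland~\cite{KMS} obtained a logarithmic average bound for univariate path lifting by charging each step to the nearest branch point. This is the closest precedent of Section~\ref{sec:branch}. In several variables, step sizes governed by the nearest singularity are used heuristically in~\cite{TVV}, and certified predictors of higher order appear in~\cite{GL}. Our certificate is a numerical form of the critical point method~\cite{GV,BPR}. The second bound in (2) uses truncation of the harmonic expansion, an idea of Diatta and Lerario~\cite{DL}; compare~\cite{TT}. Part (4) rests on the relation between $\kappa(f)$ and the distance to ill-posed systems, due to~\cite{CKMW2}.
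\end{remark}

Section~\ref{sec:prel} collects notation and elementary estimates. Section~\ref{sec:branch} shows that a typical homotopy path stays far from its own singularities, and Section~\ref{sec:track} turns this into an algorithm. Section~\ref{sec:random} uses random perturbations to solve complex systems. Section~\ref{sec:count} contains the counting algorithm and its analysis for exact data. Inexact data are treated in Section~\ref{sec:fp}.

\section{Preliminaries}\label{sec:prel}

The Weyl norm of a form $p=\sum p_JX^J$ of degree $d$ is given by $\|p\|^2=\sum p_J^2/\binom dJ$, and $\|f\|=\max_i\|f_i\|$. The associated inner product is orthogonally invariant and has reproducing kernel $\langle x,y\rangle^d$. For $x\in S^n$ let $M_f(x)=\mathrm{diag}(d_i^{-1/2})Df(x)_{|T_xS^n}$. Following~\cite{CKMW1},
$$
\mu_{\rm norm}(f,x)=\frac{\sqrt n\,\|f\|}{\smin(M_f(x))},\qquad
\kappa(f)=\max_{x\in S^n}\min\Bigl\{\mu_{\rm norm}(f,x),\frac{\|f\|}{\|f(x)\|_\infty}\Bigr\},
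$$
where $\smin$ is the least singular value. It is shown in~\cite[\S2 and \S6.4]{CKMW1} that $\kappa(f)\ge1$ and
\begin{equation}\label{eq:weyl}
\|f(x)\|_\infty\le\|f\|,\qquad \|M_f(x)\|_2\le\sqrt n\,\|f\|.
\end{equation}

\begin{lemma}\label{lem:local}
Give $\R^m$ or $\C^m$ any norm. Suppose that $DF$ is $L$-Lipschitz on the closed ball $B=\bar B(x,r)$, that $\|DF(x)^{-1}\|\le K$, and that $r\le1/(2KL)$.
\begin{description}
\item[(i)] For $y,z\in B$ we have $\|DF(y)^{-1}\|\le2K$ and $\|y-z\|\le2K\|F(y)-F(z)\|$.
\item[(ii)] If $\|F(x)\|\le r/(2K)$, then $F$ has exactly one zero in $B$.
\end{description}
\end{lemma}

\begin{proof}
The derivative of $y\mapsto y-DF(x)^{-1}F(y)$ has norm at most $1/2$ on $B$, which gives (i). In case (ii) this contraction maps $B$ into itself.
\end{proof}

If $F$ has a zero within $r/3$ of $x$, iterating this contraction, with rounding, gains one bit of the zero per iteration. We call this \emph{refining} $x$.
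\smallskip

From here to the end of Section~\ref{sec:random}, a \emph{system} is a tuple $F=(F_1,\dots,F_m)$ of complex polynomials in $m\ge2$ variables with $\deg F_i\le e_i$, for fixed $e_i\ge1$. Put
$$
e=\max e_i,\qquad \EE=e_1\cdots e_m,\qquad \delta=\sum(e_i-1),\qquad G=(X_i^{e_i}-1)_{i\le m}.
$$
Vectors carry the maximum norm and matrices the induced norm. We write $|F|$ for the maximum over $i$ of the sum of the moduli of the coefficients of $F_i$.

Homogenize $F_i$ to degree $e_i$ and $\det DF$ to degree $\delta$, and consider the resultant
$$
Q(F)=\mathrm{Res}\bigl(F_1^h,\dots,F_m^h,X_0(\det DF)^h\bigr).
$$
It vanishes exactly when $F$ has a zero at infinity or a singular zero. By B\'ezout's theorem, $Q(F)\ne0$ if and only if $F$ has $\EE$ nonsingular zeros in $\C^m$, and then it has no others. The polynomial $Q$ is homogeneous of degree
$$
\sum_i(\delta+1)\EE/e_i+m\EE\le R:=m^2e\EE .
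$$

\begin{definition}
Let $K\ge2$. A system $F$ is \emph{$K$-regular} if $|F|\le K$, $Q(F)\neq0$, and each zero $\zeta$ satisfies $\|\zeta\|\le K$ and $\|DF(\zeta)^{-1}\|\le K$.
\end{definition}

For example, $G$ is $2$-regular. In algorithms, $K$ and all tolerances are taken to be powers of two. Put $L=(4K)^{e+1}$. Since $e^2\le2^{e+1}$, every system $E$ satisfies, on the ball $\|x\|\le2K$,
\begin{equation}\label{eq:L}
\|E(x)\|,\ \|DE(x)\|,\ \mathrm{Lip}(DE)\ \le\ e^2(2K)^e|E|\ \le\ \frac{L|E|}{2K}.
\end{equation}

\begin{lemma}\label{lem:stable}
Let $F$ be $K$-regular. Its zeros are more than $1/(2KL)$ apart. If $|F'-F|\le L^{-4}$, then $F'$ is $4K$-regular. In that case each zero $\zeta$ of $F$ has exactly one zero $\zeta'$ of $F'$ within $1/(4KL)$, and $\|\zeta'-\zeta\|\le2L|F'-F|$.
\end{lemma}

\begin{proof}
The separation follows from Lemma~\ref{lem:local}(i). By~\eqref{eq:L}, $\|DF'(\zeta)^{-1}\|\le2K$ and $\|F'(\zeta)\|\le L|F'-F|/(2K)$. Apply Lemma~\ref{lem:local} to $F'$ at $\zeta$, with $2K$ and $r=1/(4KL)$. The $\EE$ zeros obtained are distinct because $4L^{-3}<1/(2KL)$.
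\end{proof}

We say that $F$ has \emph{size} $(\ell,\beta)$ if each $F_i$ is written as a sum of products of two polynomials of degree at most $e$, with at most $\ell\le2^\beta$ terms in all, and with dyadic complex coefficients of at most $\beta$ bits. If $T(s)$ is a vector of univariate polynomials with rational complex coefficients, then $F(T(s))$ can be computed exactly at cost $\ell$ times a polynomial in $m,e,\beta$ and the dense bit size of $T$. This includes evaluating $F$ and $DF$.

We cannot afford to compare all pairs of approximate zeros, so we use the following device.

\begin{lemma}\label{lem:sort}
Given $M$ dyadic points in $\R^k$ and a rational $r>0$, one can partition the points so that points at distance at most $r$ lie in the same class, and points in the same class are at distance at most $Mr$. The cost is $M$ times a polynomial in $k$, $\log M$ and the bit size of the numbers.
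\end{lemma}

\begin{proof}
For each coordinate, sort the $M$ values and cut the list at the gaps larger than $r$. Label each point by the $k$ blocks containing its coordinates, and sort the labels.
\end{proof}

\section{The branching Lemma}\label{sec:branch}

Let $H_t=(1-t)G+tF$. In this section and the next we assume that
\begin{equation}\label{eq:hyp}
H_t\text{ is $K$-regular for all }t\in[0,1].
\end{equation}
The zeros of $H_t$ then form $\EE$ analytic paths $\zeta_j:[0,1]\to\C^m$. Put $A=2^{31}K^3$.

\begin{lemma}\label{lem:branch}
There are $1$-Lipschitz functions $\varrho_j:[0,1]\to[L^{-5},1]$ with the following properties.
\begin{description}
\item[(i)] The path $\zeta_j$ extends holomorphically to the open disc of center $t$ and radius $\varrho_j(t)$. On the closed disc of half that radius, $\|\zeta_j\|\le A$.
\item[(ii)] $\displaystyle\sum_{j=1}^{\EE}\int_0^1\frac{dt}{\varrho_j(t)}=\Oh(\EE\,m^2e^2\log K)$.
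\end{description}
\end{lemma}

There may be about $\EE$ singular values of $t$ close to $[0,1]$. The point is that each singularity obstructs only the sheets that meet at it. To bound the paths on discs we use Schottky's theorem in the form of Ahlfors~\cite{Ahlfors}: if $\varphi$ is holomorphic on the unit disc and omits $0$ and $1$, then
\begin{equation}\label{eq:schottky}
\ln|\varphi(z)|\le\frac{1+|z|}{1-|z|}\bigl(7+\max\{0,\ln|\varphi(0)|\}\bigr).
\end{equation}

\begin{proof}
The set $U=\{t\in\C: Q(H_t)\ne0\}$ has finite complement. The curve $Y=\{(t,x):t\in U,\ H_t(x)=0\}$ is an unramified cover of $U$ with $\EE$ sheets. Its smooth completion is a compact Riemann surface $\XX$, possibly disconnected, with a map $\pi:\XX\to\PP^1$ extending $t$. The coordinates $x_i$ are meromorphic on $\XX$. For $b\in\XX$ let $r_b$ be the ramification index of $\pi$, and let $k_b\ge0$ be the largest order of a pole of a coordinate at $b$. Put $P=\sum_bk_b$.
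\smallskip

\noindent{\bf Step 1:} $P\le m\EE$. A general linear form $\varphi(x)$ has a pole of order $k_b$ at each $b$ with $k_b>0$, and no other poles. It therefore takes a general value $c$ at exactly $P$ points, all in $Y$. Components on which it is constant contribute to neither count. These points are isolated solutions of $H_t(x)=0$, $\varphi(x)=c$, equations of bidegrees $(1,e_i)$ and $(0,1)$ in $(t,x)$. By the multihomogeneous B\'ezout theorem~\cite{MS}, such a system has at most $\sum_i\EE/e_i$ isolated solutions.
\smallskip

\noindent{\bf Step 2:} $\sum_b(r_b-1)\le2\delta P$. Let $v(p)\in\C^\EE$ be the vector of monomials $x(p)^\alpha$ with $0\le\alpha_i<e_i$. They have degree at most $\delta$. Put
$$
V(t)=\det\bigl(v(p)\bigr)_{p\in\pi^{-1}(t)}.
$$
The square $V^2$ is symmetric in the points of the fiber, so it is a rational function on $\PP^1$. It is nonzero, because at $t=0$ the matrix is a tensor product of invertible Vandermonde matrices.

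Fix $t_0\in\PP^1$, with local coordinate $z$, and a point $b$ over it. Write $r=r_b$ and choose a local coordinate $s$ at $b$ with $z=s^r$. Then $v(s)=\sum_{j\ge-\delta k_b}v_js^j$, and the columns belonging to $b$ are the $v(\xi s)$ with $\xi^r=1$. A constant invertible change of these columns replaces them by the $r$ sums $\sum_{j\equiv i\,(r)}v_js^j$. Their orders in $s$ are distinct integers, each at least $-\delta k_b$. So these orders add up to at least $-\delta k_br+r(r-1)/2$. Doing this for all $b$ over $t_0$ gives
$$
\mathrm{ord}_{t_0}V^2\ge\sum_{\pi(b)=t_0}(r_b-1-2\delta k_b).
$$
The orders of a nonzero rational function add up to zero, and the claim follows.
\smallskip

\noindent{\bf Step 3:} Let $\BB\subset\XX$ consist of the ramification points, the poles of the coordinates, and the points where a coordinate that is not locally constant equals $0$ or $1$. There are at most $2mP$ points of the last kind. Hence
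\begin{equation}\label{eq:weight}
\sum_{b\in\BB}r_b\le2\sum_b(r_b-1)+(2m+1)P\le(4\delta+2m+1)P\le4m^2e\EE.
\end{equation}
For $p\in\BB$ put $\rho(p)=0$. For other $p$ with $\pi(p)\in\C$, let $\rho(p)\in(0,\infty]$ be the radius of the largest open disc centered at $\pi(p)$ over which $\pi$ has a holomorphic section that passes through $p$ and avoids $\BB$.

Suppose that $0<\rho(p)<\infty$. Over a small neighborhood of any point, $\pi$ is a disjoint union of maps $s\mapsto s^r$. So the section extends continuously to the closed disc. One of its boundary values $b$ lies in $\BB$, since otherwise it would extend to a larger disc. We charge $p$ to such a $b$, and we charge points of $\BB$ to themselves. In both cases $\rho(p)=|\pi(p)-\pi(b)|$.

At most $r_b$ points of a fiber $\pi^{-1}(t)$ are charged to a given $b$. Indeed, each is the endpoint of a lift of the segment $[\pi(b),t]$ that starts at $b$ and meets no further ramification point. Such a lift is determined by its germ at $b$, for which there are $r_b$ choices. With $\rho_0=L^{-5}$ we obtain
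\begin{equation}\label{eq:charge}
\sum_{\pi(p)=t}\frac1{\max\{\rho(p),\rho_0\}}\le\sum_{b\in\BB,\ \pi(b)\ne\infty}\frac{r_b}{\max\{|t-\pi(b)|,\rho_0\}}.
\end{equation}

\noindent{\bf Step 4:} Let $p_j(t)=(t,\zeta_j(t))\in Y$ and
$$
\varrho_j(t)=\min\bigl\{1,\max\{\rho(p_j(t)),\rho_0\}\bigr\}.
$$
Restricting a section to a smaller disc shows that $\rho(p_j(t'))\ge\rho(p_j(t))-|t-t'|$. So $\varrho_j$ is $1$-Lipschitz. For every $c\in\C$,
$$
\int_0^1\frac{dt}{\max\{|t-c|,\rho_0\}}\le2+2\ln(1/\rho_0)=\Oh(e\log K).
$$
With~\eqref{eq:weight} and~\eqref{eq:charge}, this proves (ii).

For (i), suppose first that $\rho(p_j(t))\ge\rho_0$. On the disc of radius $\varrho_j(t)$ each coordinate of the section is holomorphic, and it is either constant or omits $0$ and $1$. By~\eqref{eq:schottky} it is bounded by $\exp(21)K^3\le A$ on the half disc. Otherwise $\varrho_j(t)=\rho_0$. For complex $t'$ with $|t'-t|\le\rho_0$ we have $|H_{t'}-H_t|\le2K\rho_0\le L^{-4}$. Lemma~\ref{lem:stable} and the implicit function theorem then give an extension bounded by $2K$.
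\end{proof}

\section{The tracking Theorem}\label{sec:track}

\subsection{Steps of high order}

Let $q=\Oh(e\log(eK))$ be the least positive integer such that
\begin{equation}\label{eq:q}
2^{-q}\cdot5K\bigl(3(q+1)A\bigr)^e\le L^{-4}.
\end{equation}
The following procedure follows a path $\zeta=\zeta_j$, whose starting point is a tuple of roots of unity. It does not need to know $\varrho_j$.

{\small
\begin{tabbing}
nnnn\=nnn\=nnn\=\kill
\>{\tt Track}$(F,K,j)$\\
\>let $t:=0$ and let $x$ be a dyadic point within $L^{-2}$ of $\zeta(0)$\\
\>while $t<1$\\
\>\>(a) from $x$, compute $\tilde c_k$ within $2^{-q}$ of $c_k=\zeta^{(k)}(t)/k!$, for $0\le k\le q$\\
\>\>(b) let $h\le1$ be the largest power of two with $\|\tilde c_k\|(2h)^k\le2A$ for all $k\le q$\\
\>\>(c) let $s:=\min\{h,1-t\}$, let $x:=\sum_k\tilde c_ks^k$ rounded within $L^{-3}$, and let $t:=t+s$\\
\>return $x$
\end{tabbing}}

\begin{theorem}\label{th:track}
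Let $F$ have size $(\ell,\beta)$ and satisfy~\eqref{eq:hyp}. Then {\tt Track}$(F,K,j)$ returns a point within $L^{-2}$ of $\zeta_j(1)$. Each step costs $\ell\,\poly(m,e,\beta,\log K)$, and the total number of steps over all $\EE$ paths is
$$
\Oh(\EE\,m^2e^2\log K).
$$
\end{theorem}

\subsection{Proof of Theorem~\ref{th:track}}

We consider one step, assuming inductively that $\|x-\zeta(t)\|\le L^{-2}$.
\smallskip

\noindent{\bf Cost of a step.} Refining $x$ gives $c_0$ to any desired accuracy. For $k\ge1$,
$$
c_k=-DH_t(c_0)^{-1}\,[s^k]\,H_{t+s}(c_0+c_1s+\dots+c_{k-1}s^{k-1}),
$$
where $[s^k]$ extracts a coefficient. Cauchy's inequalities and Lemma~\ref{lem:branch}(i) give
\begin{equation}\label{eq:cauchy}
\|c_k\|\le A\,(2/\varrho_j(t))^k\le A(2L^5)^k.
\end{equation}
Regard the right-hand side of the recurrence as a function of $(c_0,\dots,c_{k-1})$ on the polydisc of radius $2L^{-2}$ about the exact values. There $\|DH_t^{-1}\|\le2K$ by Lemma~\ref{lem:local}(i), so the function is holomorphic and bounded by $L^{\Oh(eq)}$. It is therefore $L^{\Oh(eq)}$-Lipschitz on the polydisc of half the radius. If we evaluate it exactly and round each result, errors grow by at most this factor for each index $k$. Thus $\Oh(eq^2\log L)$ bits suffice for (a). We show next that $h>L^{-5}/8$. Hence $t$ has $\Oh(\log L)$ bits, and (b) tries $\Oh(\log L)$ values. The bound on the cost follows.
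\smallskip

\noindent{\bf Number of steps.} If $2h\le\varrho_j(t)/2$, then~\eqref{eq:cauchy} gives $\|\tilde c_k\|(2h)^k\le A+1$. So the chosen $h$ exceeds $\varrho_j(t)/8$. By the Lipschitz property, $\varrho_j\le9h$ on $[t,t+h]\cap[0,1]$. Each step but the last thus contributes at least $1/9$ to $\int_0^1dt/\varrho_j$. Lemma~\ref{lem:branch}(ii) bounds the total.
\smallskip

\noindent{\bf Correctness.} Let $T(s)=\sum_{k\le q}c_ks^k$. By (b), $\|c_k\|(2h)^k\le2A+1$, so $\|T(s)\|\le3(q+1)A$ for complex $|s|\le2h$. For these $s$ we also have $|H_{t+s}|\le5K$. The polynomial $H_{t+s}(T(s))$ vanishes to order at least $q+1$ at $s=0$. Schwarz's lemma and~\eqref{eq:q} yield
$$
\|H_{t+s}(T(s))\|\le L^{-4}\qquad\text{for }|s|\le h.
$$
For real $0\le s\le\min\{h,1-t\}$ put $\epsilon(s)=\|T(s)-\zeta(t+s)\|$. By Lemma~\ref{lem:local}(i), applied to $H_{t+s}$ at $\zeta(t+s)$,
$$
\epsilon(s)\le\frac1{2KL}\quad\Longrightarrow\quad\epsilon(s)\le2KL^{-4}\le L^{-3}<\frac1{2KL}.
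$$
Since $\epsilon$ is continuous and $\epsilon(0)=0$, it never exceeds $L^{-3}$. The new point $x$ therefore has error at most $2L^{-3}+(q+1)2^{-q}\le L^{-2}$, which completes the induction.\qed

\section{Random perturbations}\label{sec:random}

\subsection{Moving away from the discriminant}

Only $\log K$ matters in Theorem~\ref{th:track}, so crude estimates will be enough to achieve~\eqref{eq:hyp}.

\begin{lemma}\label{lem:grid}
Let $p\ne0$ be a polynomial of degree at most $R$ on $\C^\nu$. Let $\Gamma\subset\C$ be a finite set whose points are at least $\theta$ apart, and draw $w$ uniformly from $\Gamma^\nu$. Except with probability at most $\nu R(R+1)^\nu/|\Gamma|$, the polynomial $p$ has no complex zero $z$ with $\|z-w\|_1\le\theta/(4R)$.
\end{lemma}

\begin{proof}
For a multi-index $J$ and an index $i$, consider the inequality
$$
|\partial_i\partial^Jp(w)|\le(2R/\theta)\,|\partial^Jp(w)|.
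$$
Fix all coordinates but $w_i$. If the resulting univariate polynomial $\partial^Jp$ is zero, the inequality holds. If not, its logarithmic derivative shows that the inequality can fail only when $w_i$ is at distance less than $\theta/2$ from a root. This excludes at most $R$ points of $\Gamma$. At most $\nu(R+1)^\nu$ pairs $(i,J)$ have $\partial^Jp\ne0$. So, outside the stated probability, $|\partial^Jp(w)|\le(2R/\theta)^{|J|}|p(w)|$ for all $J$. Then $p(w)\ne0$, and Taylor's formula gives $|p(z)-p(w)|\le(\exp(1/2)-1)|p(w)|<|p(w)|$.
\end{proof}

To keep $\nu$ small we perturb within a special family. For $w=(a_{il},b_{il},c_i)\in\C^\nu$, where $\nu=2m^2+m$, define the system $E_w$ by
$$
(E_w)_i=\sum_la_{il}X_l^{e_i}+e_iX_i^{e_i-1}\sum_la_{li}X_l+\sum_l(b_{il}+b_{li})X_l+c_i.
$$
It is linear in $w$, and $|E_w|\le(e+1)\|w\|_1$. Taking $a_{ii}=1/(1+e_i)$ and $c_i=-1$ gives $w_0$ with $E_{w_0}=G$ and $\|w_0\|_1\le2m$. When all the $e_i$ equal $e$, the system $E_w$ is the gradient of
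$$
\Psi_w=\sum a_{il}X_iX_l^e+\sum b_{il}X_iX_l+\sum c_iX_i.
$$
For every $F$, the polynomial $w\mapsto Q(F+E_w)$ is nonzero. Indeed, $Q$ is homogeneous and $Q(G)\ne0$, so $Q(F+sG)\ne0$ for large $s$.

\begin{lemma}\label{lem:dist}
Let $|F|\le K_0$, with $K_0\ge1$, and let $0<\theta\le1$. If $Q(F+E_w)\ne0$ whenever $\|w\|_1\le\theta$, then $F$ is $(10m^4K_0/\theta^2)$-regular.
\end{lemma}

\begin{proof}
Let $\zeta$ be a zero of $F$. We first show that $\|\zeta\|\le K_1:=2mK_0/\theta$. We may assume $\|\zeta\|\ge1$. Put $x=\zeta/\|\zeta\|$ and choose $l$ with $|x_l|=1$. Let $y_i$ be the value at $x$ of the part of degree $e_i$ of $F_i$. Since $F(\zeta)=0$, we have $|y_i|\le K_0/\|\zeta\|$. Define $w$, with nonzero entries only among $a_{1l},\dots,a_{ml}$, by
$$
a_{il}x_l^{e_i}=-y_i\quad(i\ne l),\qquad (1+e_l)a_{ll}x_l^{e_l}+e_lx_l^{e_l-1}\sum_{i\ne l}a_{il}x_i=-y_l.
$$
Then $x$ is a zero at infinity of $F+E_w$. Hence $\theta<\|w\|_1\le2\|y\|_1\le2mK_0/\|\zeta\|$, as claimed.

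Now let $\|v\|_2=1$ and $y=DF(\zeta)v$. The symmetric matrix
$$
W=yv^*+\bar vy^{T}-(y^{T}v)\,\bar vv^*
$$
satisfies $Wv=y$, and its entries have modulus at most $3\|y\|_2$. Take $a=0$, $b=-W/2$ and $c=W\zeta$. Then $E_w=-W(X-\zeta)$, so $\zeta$ is a singular zero of $F+E_w$. Hence $\theta<\|w\|_1\le5m^2K_1\|y\|_2$. The spectral norm of $DF(\zeta)^{-1}$ is thus at most $10m^3K_0/\theta^2$. Changing norms costs a factor $\sqrt m$.
\end{proof}

\begin{proposition}\label{prop:perturb}
Let $|F|\le K_0$, with $K_0\ge1$, and let $0<\varepsilon\le1$. In each case below, at cost $\poly(m,e,\log(K_0/\varepsilon))$, one can compute $K\ge K_0+1$ and draw a dyadic $w$ with $(e+1)\|w\|_1\le\varepsilon$, in such a way that the stated regularity holds with probability at least $3/4$. In particular, $\log K\le\poly(m,e,\log(K_0/\varepsilon))$.
\begin{description}
\item[(i)] With $w$ real: $F+E_w$ is $K$-regular.
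\item[(ii)] With $w$ complex: $(1-t)G+t(F+E_w)$ is $K$-regular for all $t\in[0,1]$.
\end{description}
\end{proposition}

\begin{proof}
Put $N_1=\nu R(R+1)^\nu$, so that $\log N_1\le\poly(m,e)$. Given an integer $M$, let $\theta$ be the largest power of two not exceeding $\varepsilon/(2(e+1)\nu M)$, and let $\Gamma_0=\{\theta,2\theta,\dots,M\theta\}$.

For (i), let $M$ be the least power of two above $4N_1$. Apply Lemma~\ref{lem:grid} with $\Gamma=\Gamma_0$, and then Lemma~\ref{lem:dist} to $F+E_w$.

For (ii), take $\Gamma=\Gamma_0+\sqrt{-1}\,\Gamma_0$, which has $M^2$ points. Put $t_0=8^{-4(e+1)}/(K_0+3)$. For $t\le t_0$ the system is $8$-regular, by Lemma~\ref{lem:stable} applied to $G$. For $t\ge t_0$ it equals $t(F+E_{w+sw_0})$, where $s=(1-t)/t\in[0,1/t_0]$.

The multiples of $\theta/(16mR)$ in this interval number at most $N_2M$, where $N_2=68mR(e+1)\nu/(\varepsilon t_0)$. For each such $s$, apply Lemma~\ref{lem:grid} to $w\mapsto Q(F+E_{w+sw_0})$. The probability of any failure is at most $N_1N_2/M$. We let $M$ be the least power of two above $4N_1N_2$. Suppose there is no failure. Since $\|w_0\|_1\le2m$, we have $Q(F+E_{w+sw_0+z})\ne0$ for every $s\in[0,1/t_0]$ and every $\|z\|_1\le\theta/(8R)$. Lemma~\ref{lem:dist} applies to $F+E_{w+sw_0}$, with the coefficient bound $K_0+1+2/t_0$. Multiplication by $t$ increases the regularity constant by a factor of at most $1/t_0$.
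\end{proof}

\subsection{Solving complex systems}

\begin{theorem}\label{th:solve}
There is a randomized algorithm {\tt Solve} whose input is a system $F$ of size $(\ell,\beta)$, a number $K\ge\max\{2,|F|\}$, and an accuracy $\eta\in(0,1]$. Its cost is at most $\EE\,\ell\,\poly(m,e,\beta,\log(K/\eta))$.
\begin{description}
\item[(i)] It either fails or returns $\EE$ points. In the second case $F$ has exactly $\EE$ zeros, and the points approximate them bijectively within $\eta$.
\item[(ii)] If $F$ is $K$-regular, it succeeds with probability at least $3/4$.
\end{description}
Moreover, if $F$ is $K$-regular, one zero can be approximated within $\eta$ at expected cost $\ell\,\poly(m,e,\beta,\log(K/\eta))$.
\end{theorem}

\begin{proof}
We may assume $\eta\le L^{-2}/\EE$. Draw $w$ as in Proposition~\ref{prop:perturb}(ii), with $\varepsilon=\eta L^{-5}$. Run {\tt Track} on all paths to $F+E_w$, using the regularity constant of that proposition, and refine the endpoints to accuracy $\eta L^{-3}/2$. Declare failure if an operation is undefined or the cost bound given by Theorem~\ref{th:track} and the refinement is exceeded. Then verify, for each resulting point $y$, that
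$$
\|y\|\le\tfrac32K,\qquad\|DF(y)^{-1}\|\le4K,\qquad\|F(y)\|\le\frac\eta{8K}.
$$
For the matrix norm we use an upper estimate correct within a factor two. Finally, verify that Lemma~\ref{lem:sort}, applied in $\R^{2m}$ with $r=2\eta$, yields only singletons. Return the points if all tests pass.

If they pass, Lemma~\ref{lem:local} gives a nonsingular zero of $F$ within $\eta$ of each point. These $\EE$ zeros are distinct, so there are no others. This proves (i).

Let $F$ be $K$-regular, and suppose that the event of Proposition~\ref{prop:perturb}(ii) occurs. By Lemma~\ref{lem:stable}, the points approximate the zeros of $F$ bijectively within $\eta L^{-3}$. The three inequalities are then verified, by Lemma~\ref{lem:local}(i) and~\eqref{eq:L}. Two points in one class would give two zeros within $5\eta\EE<1/(2KL)$ of each other, which is impossible. This proves (ii).

For the last assertion, follow one uniformly chosen path, and allow it twice the average bound of Theorem~\ref{th:track}. By Markov's inequality, with probability at least $3/8$ we reach a point that passes the three inequalities. Repeat until this happens.
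\end{proof}

\section{Exact data}\label{sec:count}

\subsection{Margins and models}

From now on $m=n+1$, vectors carry the Euclidean norm, and matrices the spectral norm. For a tuple $g$ of $n$ real forms of degrees at most $\bD$, put $\|g\|_{\sup}=\max_{x\in S^n}\|g(x)\|_\infty$ and define its \emph{margin}
$$
\omega(g)=\min_{x\in S^n}\max\bigl\{\|g(x)\|,\ \smin(Dg(x)_{|T_xS^n})\bigr\}.
$$
The definition of $\kappa$ gives $\omega(f)\ge\|f\|/\kappa(f)\ge1/(4\kappa(f))$.

\begin{lemma}\label{lem:margin}
Let $g,g'$ be such tuples, possibly of different degrees, with $\omega(g)>0$ and $\|g-g'\|_{\sup}\le\eta\le\omega(g)/(2\sqrt n\bD)$. Then $\omega(g')\ge\omega(g)/2$, and there is a bijection $Z(g)\to Z(g')$ moving each point by an angle of at most $2\sqrt n\eta/\omega(g)$.
\end{lemma}

\begin{proof}
On a great circle, $g_i-g_i'$ is a trigonometric polynomial of degree at most $\bD$. By Bernstein's inequality its derivative is at most $\bD\eta$ in modulus. So the maps $g+t(g'-g)$ on $S^n$, for $t\in[0,1]$, all have margin at least $\omega(g)/2$. Their zeros are nonsingular. By compactness they form disjoint paths over $[0,1]$, and implicit differentiation bounds the speed by $2\sqrt n\eta/\omega(g)$.
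\end{proof}

Let $\Lambda$ be the least power of two with $\Lambda\ge16n\bD^2$. To a \emph{level} $k\ge1$ we attach
$$
\lambda=2^{-k},\qquad r=\frac\lambda{8\Lambda},\qquad\tau=\frac{\lambda^2}{2^{10}\Lambda^2}.
$$
A \emph{model} of $f$ at level $k$ is a tuple $g$ of $n$ forms with real dyadic coefficients and degrees at most $\Delta$, where $2\le\Delta\le\bD$, such that $\|f-g\|_{\sup}\le\tau^2/\Lambda^3$. Rounding the coefficients of $f$ gives a model with $\Delta=\bD$ and at most $S$ terms per form. By Lemma~\ref{lem:margin}, every model satisfies
\begin{equation}\label{eq:level}
\omega(g)\ge\lambda\qquad\text{whenever }2^k\ge8\kappa(f).
\end{equation}

Given a model, put $\Phi=\bigl(g_1,\dots,g_n,\frac12(\|X\|^2-1)\bigr)$. Its real zero set is $Z(g)$. Kellogg's inequality~\cite{Kellogg} says that a form $p$ of degree $d$ satisfies $\max_{S^n}\|\nabla p\|\le d\max_{S^n}|p|$. We have $\|g\|_{\sup}\le2$ by~\eqref{eq:weyl}. Two applications of the inequality show that $\|D\Phi\|\le\Lambda$ and $\mathrm{Lip}(D\Phi)\le\Lambda$ on the ball $\|x\|\le1+1/\bD$.

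\begin{lemma}\label{lem:test}
Let $y\in\R^m$ satisfy $\|\Phi(y)\|\le3\tau$.
\begin{description}
\item[(i)] If $\omega(g)\ge\lambda$, then $\smin(D\Phi(y))\ge\lambda/4$.
\item[(ii)] If $\smin(D\Phi(y))\ge\lambda/4$, then $\bar B(y,r)$ contains exactly one zero $\zeta_y$ of $\Phi$, and $\|y-\zeta_y\|\le r/3$. Moreover, $\smin(D\Phi)\ge\lambda/8$ on this ball, and $\|\Phi\|>2\tau$ on its boundary.
\end{description}
\end{lemma}

\begin{proof}
The point $x=y/\|y\|$ is within $6\tau$ of $y$. Hence $\bar B(y,r)$ lies in the ball of radius $1+1/\bD$, and $\|g(x)\|\le9\Lambda\tau<\min\{\lambda,1/\bD\}$.

In case (i) it follows that $\|Dg(x)v\|\ge\lambda\|v\|$ for $v\perp x$. By Euler's identity,
$$
D\Phi(x)(v+sx)=\bigl(Dg(x)v+s\,\mathrm{diag}(\deg g_i)\,g(x),\ s\bigr).
$$
If this vector has norm $a$, then $|s|\le a$ and $\lambda\|v\|\le2a$. So $\smin(D\Phi(x))\ge\lambda/3$, and $\smin(D\Phi(y))\ge\lambda/3-6\Lambda\tau\ge\lambda/4$.

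For (ii), apply Lemma~\ref{lem:local} with $K=4/\lambda$ and $L=\Lambda$. The zero is within $24\tau/\lambda\le r/3$ of $y$. On the boundary, $\|\Phi\|\ge r\lambda/8-3\tau=(16\Lambda-3)\tau$.
\end{proof}

The next lemma will certify that no zero has been missed. Take all the $e_i$ equal to $2\Delta-1$ and put
$$
P_w=\|\Phi\|^2+\tau^2\sum_iX_i^{2\Delta}+\Psi_w,\qquad\text{so that}\quad\nabla P_w=\nabla P_0+E_w.
$$

\begin{lemma}\label{lem:crit}
Let $w$ be real with $\|w\|_1\le\tau^2/2$. Every $z\in S^n$ with $\|g(z)\|\le\tau$ lies in a connected subset of $\{x\in\R^m:\|\Phi(x)\|\le2\tau\}$ that contains a critical point of $P_w$.
\end{lemma}

\begin{proof}
We have $|\Psi_w(x)|\le\frac12\tau^2\max\{1,\|x\|_\infty^{2\Delta}\}$. Hence $P_w(z)\le\frac52\tau^2$, and $P_w\ge\|\Phi\|^2-\frac12\tau^2$ on $\R^m$. Let $W$ be the component of $\{P_w\le P_w(z)\}$ containing $z$. On $W$ we have $\|\Phi\|^2\le3\tau^2$, so $W$ is compact. A point minimizing $P_w$ on $W$ is critical. Otherwise a short segment in the direction $-\nabla P_w$ would stay in $W$ and lower the value.
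\end{proof}

For large $\bD$ there are models of much smaller degree. A form $p$ of degree $d$ is uniquely a sum $\sum_l\|X\|^{d-l}p_l$, where $l\equiv d\pmod 2$ and $p_l$ is a harmonic form of degree $l$.

\begin{lemma}\label{lem:harm}
For $x\in S^n$ and $\Delta>0$,
$$
\Bigl|\sum_{l>\Delta}p_l(x)\Bigr|\le3^{n/2}\exp\Bigl(-\frac{\Delta^2}{16d}\Bigr)\|p\|.
$$
\end{lemma}

\begin{proof}
We use standard facts on spherical harmonics~\cite{Muller}. The summands of the decomposition are inequivalent irreducible representations of $O(n+1)$, so they are orthogonal for the Weyl product. On the sphere, the reproducing kernel of the $l$th summand is $c_lC_l(\langle x,y\rangle)$. Here $c_l\ge0$, and $C_l$ is the Gegenbauer polynomial normalized by $C_l(1)=1$. Thus $t^d=\sum c_lC_l(t)$. By Cauchy--Schwarz, the left-hand side of the claim is at most $\|p\|(\sum_{l>\Delta}c_l)^{1/2}$.

Laplace's formula states that $C_l(\cosh\theta)$ is the mean of $(\cosh\theta+v_1\sinh\theta)^l$ over $v\in S^{n-1}$. By convexity, $\cosh\theta+v_1\sinh\theta\ge\exp(v_1\theta)$. The cap $v_1\ge1/2$ has relative measure at least $3^{-n}$, since $3^n$ such caps cover $S^{n-1}$. So $C_l(\cosh\theta)\ge3^{-n}\exp(l\theta/2)$ for $\theta>0$, and
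$$
\sum_{l>\Delta}c_l\le3^n\exp(-\Delta\theta/2)\cosh^d\theta\le3^n\exp(d\theta^2/2-\Delta\theta/2).
$$
Take $\theta=\Delta/(2d)$.
\end{proof}

\begin{proposition}\label{prop:model}
A model at level $k$ with $\Delta^2=\Oh(\bD(n+k+\log\bD))$, and with coefficients of $\poly(n,\bD,k)$ bits, can be computed at cost $\binom{n+\bD}n\poly(n,\bD,k)$.
\end{proposition}

\begin{proof}
Let $\Delta=\min\{\bD,\lceil c\sqrt{\bD(n+k+\lceil\log\bD\rceil)}\rceil\}$, for a large constant $c$. Round each $f_i$ to a dyadic form $p$ within $\tau^2/(3\Lambda^3)$ in the Weyl norm. If $d=d_i\le\Delta$, keep $p$.

Otherwise discard the components with $l>\Delta$. Since $\log(\Lambda^3/\tau^2)=\Oh(k+\log(n\bD))$, Lemma~\ref{lem:harm} bounds the error by $\tau^2/(3\Lambda^3)$. Divide what remains by the power of $\|X\|^2$ that brings its degree to $\Delta$ or $\Delta-1$. This does not change its values on $S^n$. Then round again, with the same tolerance.

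The operator $p\mapsto\|X\|^2\sum_i\partial_i^2p$ acts on the $l$th summand as multiplication by $(d-l)(d+l+n-1)$, and these integers are distinct. By Lagrange interpolation, the truncation is a polynomial of degree at most $d/2$ in this operator, with rational coefficients of $\poly(n,\bD)$ bits. Each application of the operator, and each exact division by $\|X\|^2$, costs $\binom{n+d}n\poly(n,\bD,k)$.
\end{proof}

\subsection{The counting algorithm}

{\small
\begin{tabbing}
nn\=nnn\=nnn\=nnn\=\kill
\>{\tt Count}$(f)$\\
\>for $k=1,2,\dots$\\
\>\>compute a model $g$ of $f$ at level $k$ and repeat $k$ times\\
\>\>\>(a) obtain $w$ and $K$ from Proposition~\ref{prop:perturb}(i), for $\nabla P_0$ and $\varepsilon=\tau^2$\\
\>\>\>(b) run {\tt Solve}$(\nabla P_w,K,\tau/\Lambda^2)$; if it fails, skip (c) and (d)\\
\>\>\>(c) let $\mathcal Y$ list the real parts $y$ of the returned points with $\|\Phi(y)\|\le3\tau$\\
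\>\>\>(d) if $\smin(D\Phi(y))\ge\lambda/4$ for all $y\in\mathcal Y$\\
\>\>\>\>then HALT and return half the number of distinct $\zeta_y$, $y\in\mathcal Y$
\end{tabbing}}

The tests in (c) and (d) are done exactly. The second asks whether a rational matrix is positive semidefinite.

To count the distinct $\zeta_y$ when $\mathcal Y$ is not empty, refine each $y$ to within $\eta'=\tau/(\Lambda^3|\mathcal Y|)$ of $\zeta_y$, and apply Lemma~\ref{lem:sort} with radius $2\eta'$. Points with the same zero fall in the same class. Conversely, points $y,y'$ in one class have $\|\zeta_y-\zeta_{y'}\|\le(2\sqrt m+2)\tau/\Lambda^3<r/2$. Then $\zeta_y=\zeta_{y'}$, by Lemma~\ref{lem:test}(ii).

The algorithm of Theorem~\ref{th:main} interleaves two copies of {\tt Count} and stops when either halts. One copy uses rounded models, and the other uses those of Proposition~\ref{prop:model}.

\subsection{Proof of Theorem~\ref{th:main}(1--3) and (5)}

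\noindent{\bf Proof of Part (1).} Suppose that {\tt Count} halts at level $k$. Let $z\in S^n$ satisfy $\|g(z)\|\le\tau$. Take the connected set $W$ and the critical point $x\in W$ of Lemma~\ref{lem:crit}. By Theorem~\ref{th:solve}(i), some returned point has real part $y$ with $\|y-x\|\le\sqrt m\,\tau/\Lambda^2\le\tau/\Lambda<r$. Then $\|\Phi(y)\|\le3\tau$, so $y\in\mathcal Y$. By Lemma~\ref{lem:test}(ii), $W$ avoids the boundary of $\bar B(y,r)$. As $W$ is connected and contains $x$, it lies in this ball, and so does $z$.

This has two consequences. First, every zero of $g$ on $S^n$ is one of the $\zeta_y$. Second, every $z$ as above satisfies
$$
\smin(Dg(z)_{|T_zS^n})\ge\smin(D\Phi(z))\ge\lambda/8\ge\tau,
$$
so $\omega(g)\ge\tau$. Lemma~\ref{lem:margin} now gives $|Z(f)|=|Z(g)|$, and the output is correct.

Let $k_0=\lceil\log(8\kappa(f))\rceil$. At a level $k\ge k_0$, the test in (d) always passes, by~\eqref{eq:level} and Lemma~\ref{lem:test}(i). By Proposition~\ref{prop:perturb}(i) and Theorem~\ref{th:solve}(ii), each repetition reaches (d) with probability at least $9/16$. So a level $k>k_0$ is reached with probability at most $2^{1-k}$, and the algorithm halts almost surely.
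\medskip

\noindent{\bf Proof of Part (2).} Suppose the model has at most $S'$ terms per form. Writing $\partial_i\|\Phi\|^2=2\sum_j\Phi_j\partial_i\Phi_j$, we present $\nabla P_w$ with $\ell=S'\poly(n)$. Both $\beta$ and $\log K$ are at most $\poly(n,\bD,k)$, and $\EE=(2\Delta-1)^{n+1}$. By Theorem~\ref{th:solve} and Lemma~\ref{lem:sort}, the repetitions at level $k$ cost
$$
S'(2\Delta-1)^n\poly(n,\bD,k).
$$
If $T(k)$ is an increasing bound for the whole cost of level $k$, the expected total cost is at most
\begin{equation}\label{eq:total}
k_0T(k_0)+\sum_{k>k_0}2^{1-k}T(k).
\end{equation}
For rounded models, $T(k)=S(2\bD-1)^n\poly(n,\bD,k)$, which gives the first bound.

For the models of Proposition~\ref{prop:model} we have $S'\le\binom{n+\Delta}n\le3^n(1+\Delta/n)^n$. So, for a constant $C_1\geq 6$,
$$
S'(2\Delta-1)^n\le\Bigl(6\Delta+\frac{6\Delta^2}n\Bigr)^n\le(C_1\bD)^n\Bigl(1+\frac kn\Bigr)^n\Bigl(1+\frac{\log\bD}n\Bigr)^n.
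$$
The last factor is at most $\bD^2$, and $\binom{n+\bD}n\le(6\bD)^n$. We may thus take $T(k)=(C_1\bD(1+k/n))^n\poly(n,\bD,k)$. Since $(1+k/n)^n\le4^n\exp(k/4)$, the series in~\eqref{eq:total} is at most $(4C_1\bD)^n\poly(n,\bD)$. As $k_0\le4+\log\kappa(f)$, the second bound follows.
\medskip

\noindent{\bf Proof of Part (3).} Take $k=\lceil\log(8\bar\kappa)\rceil$ and the rounded model $g$. By~\eqref{eq:level} we know in advance that $\omega(g)\ge\lambda$, so $|Z(f)|=|Z(g)|$ and no certificate is needed. We solve a perturbation of $\Phi$ itself. Its degrees are $(d_1,\dots,d_n,2)$, so $\EE=2\DD$.

Apply Proposition~\ref{prop:perturb}(i) to $\Phi$. Choose $\varepsilon$ so that $\|E_w\|$, $\|DE_w\|$ and $\mathrm{Lip}(DE_w)$ are at most $\lambda\tau/(16\Lambda)$ on the ball of radius $2$. By~\eqref{eq:L} this needs only $\log(1/\varepsilon)\le\poly(n,\bD,k)$. Run {\tt Solve}$(\Phi+E_w,K,\tau/\Lambda^2)$, with a new $w$ each time, until it succeeds. The expected number of trials is less than two. Form $\mathcal Y$ as in (c). By Lemma~\ref{lem:test}, each $y\in\mathcal Y$ determines a zero $\zeta_y\in Z(g)$.

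Conversely, let $\zeta\in Z(g)$. By Lemma~\ref{lem:test}(i), the derivative of $\Phi+E_w$ at $\zeta$ has least singular value at least $\lambda/8$. Lemma~\ref{lem:local}, with constants $8/\lambda$ and $2\Lambda$, gives a real zero of $\Phi+E_w$ within $\tau/\Lambda$ of $\zeta$. So some returned point has real part $y$ within $2\tau/\Lambda$ of $\zeta$. Then $y\in\mathcal Y$ and $\zeta_y=\zeta$. We return half the number of distinct $\zeta_y$. Theorem~\ref{th:solve} gives the cost.
\medskip

\noindent{\bf Proof of Part (5).} Both algorithms end with $\omega(g)\ge\tau$, and with a point $x$ within $\tau/\Lambda^3$ of each zero of $g$. By Lemma~\ref{lem:margin}, $\omega(f)\ge\tau/2$, and the angle between $x$ and the corresponding zero $\zeta$ of $f$ is at most $(2+2\sqrt n)\tau/\Lambda^3\le\tau/\Lambda^2$. Also, $\mu_{\rm norm}(f,\zeta)\le\sqrt{n\bD}/\omega(f)\le2\sqrt{n\bD}/\tau$.

We use the $\gamma$-theorem on the sphere~\cite{DPM} and the bound $\gamma\le\frac12\bD^{3/2}\mu_{\rm norm}$, both recalled in~\cite[\S4]{CKMW1}. Together they say that the Newton iterates of $x_0\in S^n$ satisfy $d(x_j,\zeta)\le2^{1-2^j}d(x_0,\zeta)$, for the angular distance $d$, whenever
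$$
d(x_0,\zeta)\le\frac{3-\sqrt7}{\bD^{3/2}\mu_{\rm norm}(f,\zeta)}.
$$
The right-hand side is at least $\tau/(6\sqrt n\bD^2)>\tau/\Lambda^2$.\qed

\section{Finite precision}\label{sec:fp}

The algorithms work on binary strings. Their internal roundings are deliberate and have been accounted for, and the multiprecision arithmetic is included in the cost. The only remaining error is the one in the data.
\medskip

\noindent{\bf Proof of Theorem~\ref{th:main}(4).} Let $f'$ be the system actually supplied, so that $\|f'-f\|\le u\|f\|$. The function
$$
\frac{\|f\|}{\kappa(f)}=\min_{x\in S^n}\max\Bigl\{\frac{\smin(M_f(x))}{\sqrt n},\ \|f(x)\|_\infty\Bigr\}
$$
is $1$-Lipschitz in $f$. This follows from~\eqref{eq:weyl}, because $M_f(x)$ and $f(x)$ are linear in $f$. If $u\le1/(2\kappa(f))$, the function is at least $\|f\|/(2\kappa(f))$ on the whole segment from $f$ to $f'$. All real zeros along this segment are therefore nonsingular, and $\#_\R(f')=\#_\R(f)$ as in Lemma~\ref{lem:margin}. Since $\|f'\|\le\frac32\|f\|$, we also have $\kappa(f')\le3\kappa(f)$. Parts (1)--(3), applied to $f'$, give the result after enlarging the universal constants.\qed

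\end{document}
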